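# Mass equidistribution for Saito–Kurokawa lifts, unconditionally and with a power saving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass of a Saito–Kurokawa Hecke eigenform of weight $k$ equidistributes on $\mathrm{Sp}_4(\mathbb Z)\backslash\mathbb H_2$ with error $O(k^{-\delta})$, and likewise its zero divisor. Both statements were previously known only under the Generalized Riemann Hypothesis, and without a power saving. The proof carries the Silberman–Venkatesh microlocal lift across the theta correspondence.

## 1. Introduction

Let $\mu$ be the invariant probability measure on $\mathcal A=\mathrm{Sp}_4(\mathbb Z)\backslash\mathbb H_2$. For a Siegel cusp form $F$ of weight $k$, let $\mu_F$ be the probability measure proportional to $|F(Z)|^2(\det Y)^k\,d\mu$, where $Y=\operatorname{Im}Z$. Cogdell and Luo [CL] conjectured, in every degree, that $\mu_F\to\mu$ for Hecke eigenforms as $k\to\infty$.

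**Previous results.**

- Holowinsky and Soundararajan [HS] proved the conjecture in degree one, with a logarithmic saving.
- For Ikeda lifts, Liu [Li] and Katsurada–Kim [KK] treated certain degenerate Eisenstein series as test functions.
- The best result in degree two is due to Jääsaari, Lester and Saha [JLS]. **Assuming GRH** for automorphic $L$-functions, including quadratic twists of elliptic cusp forms, they proved the conjecture for Saito–Kurokawa lifts and deduced equidistribution of the zero divisors. Their theorems state no rate.
- De Faveri and Shem-Tov [dFS] proved quantum unique ergodicity for the analogous Maass lifts on a hyperbolic 4-manifold. They use measure rigidity, which, as they note, does not apply in the weight aspect.

**New results.** We remove GRH and obtain a power saving. As far as we know, such a rate was not known even under GRH.

**Theorem 1.** *There is an absolute constant $0<\delta<1$ such that, for every Hecke eigenform $F\in S_k(\mathrm{Sp}_4(\mathbb Z))$ that is a Saito–Kurokawa lift and every bounded Lipschitz function $\Phi$ on $\mathcal A$,*
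$$|\mu_F(\Phi)-\mu(\Phi)|\ll k^{-\delta}\big(\|\Phi\|_\infty+\operatorname{Lip}\Phi\big).$$
*In particular $\mu_F(\Phi)\to\mu(\Phi)$ for every bounded continuous $\Phi$.*

**Corollary 2.** *(a) If $B\subset\mathcal A$ is a ball with centre in a fixed compact set and radius in $[k^{-\delta/14},1]$, then $\mu_F(B)/\mu(B)=1+O(k^{-\delta/14})$.*

*(b) Let $Z_F\subset\mathbb H_2$ be the zero divisor of $F$, and let $\omega_0=-\frac{i}{2\pi}\partial\bar\partial\log\det Y$. For every smooth compactly supported $(2,2)$-form $\Upsilon$,*
$$\frac1k\int_{Z_F}\Upsilon=\int_{\mathbb H_2}\omega_0\wedge\Upsilon+O_\Upsilon(k^{-\delta/4}).$$

We do not compute $\delta$, and we make no claim about eigenforms that are not lifts.

**Method.** The microlocal lift of Silberman and Venkatesh [SV], which extends work of Zelditch and Wolpert, has two steps.

1. Replace the eigenfunction by other vectors in the same irreducible representation. Integration by parts shows that the mass hardly changes.
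2. Use the centre of the enveloping algebra to obtain differential equations for the lifted distribution. Divide by the spectral parameter and keep the leading term.

For holomorphic forms, step 2 gives only invariance under a compact group. We therefore apply it on the other side of the theta correspondence.

Step 1 replaces $|F|^2$ by a sum $\mathcal M$ of squares of theta lifts (§3). The values of $\mathcal M$ are those of a distribution $D$ on $\mathrm{Mp}_4(\mathbb Z)\backslash\mathrm{Mp}_4(\mathbb R)$, tested against theta series (§4). The rescaled Casimir operator of $\mathrm{Mp}_2$ gives a Klein–Gordon equation for $D$ along a unipotent subgroup. This equation forces $D$ to be small on bounded functions (§5). The unbounded part of a theta series is estimated directly (§6).

The combination of Cauchy–Schwarz with equidistribution of translates follows Venkatesh [Ve] and Nelson–Venkatesh [NV]. Section 4 is a form of Rallis's doubling; see Nelson [Ne] for another use of theta lifts in studying mass distribution.

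**Conventions.** We may assume that $k$ is even and large. Implied constants do not depend on $k$ or $F$. We write $e(x)=e^{2\pi ix}$, and $\varepsilon>0$ is small. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The symbol $\mathcal S(\phi)$ denotes a Schwartz seminorm, independent of $k$, which may change from line to line. The norm $\|\cdot\|_{C^d}$ is the supremum of the left-invariant derivatives of order at most $d$.

## 2. Preliminaries

### 2.1. Theta series

Let $L=\mathbb Z^5$ with $Q(x)=x_1x_2+x_3x_4-x_5^2$, and let $(v,v)=2Q(v)$. The dual lattice satisfies $L'/L=\mathbb Z/2$. Identify $V=L\otimes\mathbb R$ with $\mathbb C\times\mathbb R^3$ so that $2Q(v)=|v^+|^2-|v^-|^2$, and put $|v|^2=|v^+|^2+|v^-|^2$.

Let $G=\mathrm{SO}_0(V)$ and $K=\mathrm{SO}(2)\times\mathrm{SO}(3)$. Let $\Gamma$ be the stabilizer of $L$ in $G$, and $X=\Gamma\backslash G$. Then $X/K=\mathcal A$.

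For $r=1,2$ let $H_r=\mathrm{Mp}_{2r}(\mathbb R)$, $\Gamma_r=\mathrm{Mp}_{2r}(\mathbb Z)$ and $[H_r]=\Gamma_r\backslash H_r$. These quotients and $X$ carry probability measures. The Weil representation of $H_r\times G$ on $L^2(V^r)$ satisfies $\omega(x)\phi(\mathbf v)=\phi(x^{-1}\mathbf v)$ and
$$\omega(\mathbf n(B))\phi(\mathbf v)=e\Big(\tfrac12\sum B_{ij}(v_i,v_j)\Big)\phi(\mathbf v),\qquad \omega(\mathbf m(a))\phi(\mathbf v)=(\det a)^{5/2}\phi(\mathbf va).$$
Here $\mathbf n(B)=\begin{pmatrix}1&B\\0&1\end{pmatrix}$ and $\mathbf m(a)=\operatorname{diag}(a,{}^ta^{-1})$, with $\det a>0$.

For a row vector $\xi\in\mathbb R^{2r}$ and $v\in V$, put $\mathsf L_v(\xi)=\sum_j\big(\frac{\xi_j}{2\pi i}\partial_v^{(j)}+\xi_{r+j}(v,v_j)\big)$. Then
$$\omega(h)^{-1}\mathsf L_v(\xi)\,\omega(h)=\mathsf L_v(\xi h).\tag{1}$$

For a Schwartz function $\phi$, the series
$$\Theta(h;\phi)=\sum_{\lambda\in(L')^r}(\omega(h)\phi)(\lambda)\,\mathfrak e_\lambda\in\mathbb C[(L'/L)^r]$$
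satisfies $\Theta(\gamma h;\phi)=\varrho_r(\gamma)\Theta(h;\phi)$ for $\gamma\in\Gamma_r$. Here $\varrho_r$ is the finite Weil representation, which is unitary.

### 2.2. The Fock model

The Hermite functions in $L^2(V)$ form the algebra $\mathcal P=\mathbb C[z_+,z_-,w_1,w_2,w_3]$. Its monomials are orthogonal, and each variable is adjoint to its derivative. Let $N_+,N_-,N_w$ be the partial degree operators and $\mathcal N$ their sum.

The weight operator of $H_1$ is $N_++N_--N_w-\frac12$. The group $\mathrm{SO}(2)\subset K$ is generated by $J=N_+-N_-$, and $\mathrm{SO}(3)$ rotates $w$. The raising and lowering operators of $H_1$ and of $G$ are
$$E=z_+z_-+\tfrac12\Delta_w,\qquad E^*=\partial_{z_+}\partial_{z_-}+\tfrac12w\cdot w,$$
$$P_a=z_+w_a+\partial_{z_-}\partial_{w_a},\qquad P_a^*=\partial_{z_+}\partial_{w_a}+z_-w_a .$$
The unit vector $\varphi_k=z_+^k/\sqrt{k!}$ is the function $c_k(v^+)^ke^{-\pi|v|^2}$, where $c_k^2\asymp(2\pi)^k/k!$.

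### 2.3. Quoted results on the lift

Put $\kappa=k-\frac12$. Let $S_\kappa$ be the space of holomorphic cusp forms of weight $\kappa$ and type $\varrho_1$. It is isomorphic to Kohnen's plus space [EZ, §5]. Its elements have expansions
$$g(\tau)=\sum_{s=0,1}\ \sum_{0<n\in\mathbb Z-s^2/4}c(n)e(n\tau)\mathfrak e_s.$$
Set $c(n)=0$ for other $n\in\frac14\mathbb Z$. We view $g$ as a function on $H_1$ in the usual way.

The eigenform $F$ comes from an eigenform $g\in S_\kappa$, with Shimura lift $f\in S_{2k-2}(\mathrm{SL}_2(\mathbb Z))$. We take $g$ with real coefficients and norm one. It generates a discrete series representation $\pi$, with orthonormal basis $g_i\in\mathbb R_{>0}E^ig$, $i\ge0$. Put
$$\beta(n)^2=|c(n)|^2\,\Gamma(\kappa-1)(4\pi n)^{1-\kappa}.$$
For $\varphi\in\mathcal P$ and a cusp form $g'$, define the theta lift
$$\theta(\varphi,g')(x)=\int_{[H_1]}\langle\Theta(h;\omega(x)\varphi),g'(h)\rangle\,dh\qquad(x\in X).$$

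We use three known results. All $L$-functions have centre $\frac12$, so $L(\frac32,f)\asymp1$ by Deligne's bound.

**(Q1)** (Oda [Od]; Borcherds [Bo, Theorem 14.3].) Up to complex conjugation and a nonzero factor depending only on $k$, the function $u_0=\theta(\varphi_k,g)$ is the Saito–Kurokawa lift of $g$, viewed on $G$. In particular $|u_0|^2dx/\|u_0\|^2$ projects to $\mu_F$.

**(Q2)** (Kohnen–Skoruppa [KS].) The ratio $\|F\|^2/\|g\|^2$ is $L(\frac32,f)$ times a constant depending only on $k$. The Fourier–Jacobi coefficients $F_m$ of $F$ satisfy $\|F_m\|^2=m^{k-2}b(m)\|F_1\|^2$, where
$$\sum_m b(m)m^{-s}=\zeta(s-1)\zeta(s)L(s-\tfrac12,f)/\zeta(2s).$$

**(Q3)** (Kohnen–Zagier [KZ].) For fundamental discriminants $d<0$,
$$\beta(|d|/4)^2\asymp \frac{L(\frac12,f\otimes\chi_d)}{k\,L(1,\mathrm{sym}^2f)}.$$
The Hecke relations give $\beta(|d|m^2/4)\ll m^\varepsilon\beta(|d|/4)$. By the convexity bound and $L(1,\mathrm{sym}^2f)\gg k^{-\varepsilon}$ [HL],
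$$\beta(n)^2\ll k^{-1}(kn)^{1/2+\varepsilon}\ll k^{-1/3}n.\tag{2}$$

For $h\in H_1$ let $y(h)=|(0,1)h|^{-2}$. Let $W_{i,n}(h)$ be the $n$-th Fourier coefficient of $x\mapsto g_i(\mathbf n(x)h)$.

**Lemma 3.** *We have $\sum_{n\le N}\beta(n)^2\ll1+N/k$ for every $g\in S_\kappa$ of norm one. Also $\sum_{i\le k}|W_{i,n}(h)|^2\le4k\,\beta(n)^2y(h)$.*

*Proof.* The strip $0\le x\le1$, $y>y_0$ meets each $\mathrm{SL}_2(\mathbb Z)$-orbit $O(1+1/y_0)$ times. Apply Parseval on this strip with $y_0=k/(8\pi N)$. Each $n\le N$ contributes at least $\beta(n)^2/2$, which proves the first claim.

Put $a=\kappa-1$. Let $\ell_i(u)\propto u^{a/2}e^{-u/2}L_i^a(u)$ be the orthonormal Laguerre functions in $L^2(\mathbb R_{>0})$. Applying the raising operator gives
$$|W_{i,n}(h)|^2=a\,\beta(n)^2y\,\ell_i(4\pi ny)^2,\qquad y=y(h).$$
The function $\ell_i$ is an eigenfunction of $-\frac d{du}u\frac d{du}+\frac{a^2}{4u}+\frac u4$ with eigenvalue $i+\kappa/2$. So a unit vector $\ell$ in the span of $\ell_0,\dots,\ell_k$ satisfies
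$$\|\ell\|_\infty^2\le2\int|\ell\ell'|\le\frac2a\int\Big(u|\ell'|^2+\frac{a^2}{4u}|\ell|^2\Big)\le\frac{4k}a.$$
Hence $\sum_{i\le k}\ell_i(u)^2\le4k/a$. ∎

## 3. The microlocal lift

Let $0<\eta<1$ and $\alpha(j)=\chi\big(2(j-k)/(\eta k)\big)$. Put $A=\alpha(\mathcal N)$ and
$$\mathcal M(x)=\sum_{\varphi}\alpha(\deg\varphi)\sum_{i=0}^k|\theta(\varphi,g_i)(x)|^2,$$
where $\varphi$ runs over the normalized monomials. We show that $\mathcal M$ represents $\mu_F$ and has large total mass.

The pairing $\theta$ is $H_1$-invariant, so $\theta(E\mathcal P,g)=0$. Since $P_a^*z_+^k=E(z_+^{k-1}w_a)$, the vector $u_0$ has lowest weight. It generates a holomorphic discrete series $\Pi\subset L^2(X)$. Let $\Pi_\ell$ be the eigenspace $J=k+\ell$ in $\Pi$. It is spanned by the $P^\nu u_0$ with $|\nu|=\ell$.

**Lemma 4.** *Let $\varphi$ be a monomial with $J\varphi=j\varphi$. If $|j|<k$, then $\theta(\varphi,g_i)=0$. If $j=k+\ell$ with $\ell\ge0$, then $\theta(\varphi,g_i)\in\Pi_\ell$. If $j=-k-\ell$, its complex conjugate lies in $\Pi_\ell$.*

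*Proof.* The function $\theta(\varphi,g_i)$ is a multiple of $\theta(E^{*i}\varphi,g)$. The map $\theta(\cdot,g)$ kills $E\mathcal P$ and all weights other than $\kappa$. Modulo $E\mathcal P$ we can remove all factors $z_+z_-$ without changing the weight or $j$. The remaining monomials of weight $\kappa$ are
$$z_+^{k+|\nu|}w^\nu=P^\nu z_+^k,\qquad z_-^{k+|\nu|}w^\nu=(P^*)^\nu z_-^k.$$
Finally $\theta(\bar\varphi_k,g)=\bar u_0$, by the substitution $\tau\mapsto-\bar\tau$, because $g$ has real coefficients. ∎

The next lemma is our version of the integration by parts in [SV].

**Lemma 5.** *For real bounded Lipschitz $\Phi$ on $\mathcal A$ and a unit vector $u\in\Pi_\ell$,*
$$\int_X\Phi|u|^2=\mu_F(\Phi)+O\big(\sqrt{\ell/k}\,\operatorname{Lip}\Phi\big).$$

*Proof.* Put $\Phi_0=\Phi-\mu_F(\Phi)$. Let $\tau_\ell$ be the norm of the Hermitian form $\langle\Phi_0u,u\rangle$ on $\Pi_\ell$. Then $\tau_0=0$.

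Let $\mathcal C=\sum_aP_aP_a^*$, and let $\Omega_3\ge0$ be the Casimir operator of $\mathrm{SO}(3)$. The Casimir operator of $G$ is $J^2-3J+\Omega_3-2\mathcal C$, and it acts on $\Pi$ by $k^2-3k$. Hence on $\Pi_\ell$
$$2\mathcal C=\ell(2k+\ell-3)+\Omega_3\ge k\ell.$$

Our Hermitian form is $K$-invariant. So for $\ell\ge1$ its norm is attained at a unit vector $u$ with $\mathcal Cu=cu$, where $c=\sum_a\|P_a^*u\|^2\ge k\ell/2$. Integrating by parts,
$$c\langle\Phi_0u,u\rangle=\sum_a\langle\Phi_0P_a^*u,P_a^*u\rangle+\sum_a\langle(P_a^*\Phi)u,P_a^*u\rangle .$$
Thus $\tau_\ell\le\tau_{\ell-1}+O((k\ell)^{-1/2}\operatorname{Lip}\Phi)$. Sum over $\ell$. ∎

A monomial has $|j|\le\deg\varphi$, so only $\ell\le\eta k$ occurs in $\mathcal M$. Lemmas 4 and 5 give
$$\mu_F(\Phi)=\frac{\int_X\Phi\mathcal M}{\int_X\mathcal M}+O(\sqrt\eta\,\operatorname{Lip}\Phi).\tag{3}$$

**Lemma 6.** $\|u_0\|^2\gg1/k$.

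*Proof.* Distinct eigenforms have orthogonal lifts. By (Q1) and (Q2), all singular values of $\theta(\varphi_k,\cdot)$ on $S_\kappa$ are therefore comparable. It suffices to find one nonzero $\wp\in S_\kappa$ with $\|\theta(\varphi_k,\wp)\|^2\gg\|\wp\|^2/k$.

Take the Poincaré series $\wp$ formed from $e(\tau)\mathfrak e_0$. Unfolding, together with the bound $\beta(1)\ll1$ from Lemma 3, gives $\|\wp\|^2\ll\Gamma(k-\frac32)(4\pi)^{-k}$. Unfolding also gives, up to an absolute constant factor,
$$\theta(\varphi_k,\wp)(x)=c_k\Gamma(k)(2\pi)^{-k}\sum_{\lambda\in L,\ Q(\lambda)=1}\Big(\overline{(x^{-1}\lambda)^+}\Big)^{-k}.$$
Here $|(x^{-1}\lambda)^+|^2=2+|(x^{-1}\lambda)^-|^2$.

Choose $x_0$ so that $(x_0^{-1}\lambda)^-=0$ for exactly one pair $\pm\lambda_0$ in this sum. In a fixed small neighbourhood of $x_0$, the other terms total $O((2+c)^{-k/2})$ for some $c>0$. The terms $\pm\lambda_0$ are equal, since $k$ is even. They have size $\asymp2^{-k/2}$ on the set $|(x^{-1}\lambda_0)^-|\le k^{-1/2}$, which has measure $\gg k^{-3/2}$. Hence
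$$\|\theta(\varphi_k,\wp)\|^2\gg k^{-5/2}\Gamma(k)(4\pi)^{-k}\gg\|\wp\|^2/k.\qquad∎$$

**Lemma 7.** $\int_X\mathcal M\gg\eta^{13}k^3$.

*Proof.* We use the Rallis–Schiffmann vector [RS], written in the Fock model:
$$\psi=\sum_{j\ge0}\frac{(-1)^j\sqrt{k!}}{j!\,(k+j)!}\,z_+^{k+j}z_-^j\big(\tfrac12w\cdot w\big)^j.$$
The $j$-th term has squared norm $(3/2)_j/(k+1)_j$. By Gauss's summation formula, $\|\psi-\varphi_k\|^2=3/(2k-3)$.

Termwise differentiation gives $E^*\psi=P_a^*\psi=0$ as distributions. Thus the matrix coefficients $s\mapsto\langle\omega(s)\psi,\varphi\rangle$ are holomorphic sections of a line bundle over the symmetric space of $H_1\times G$. This holds for Schwartz $\varphi$, and then for all $\varphi\in L^2(V)$ by uniform approximation.

The maximal compact subgroup acts on $\psi$ and on $g\otimes u_0$ by the same character. A holomorphic section transforming by that character is unique up to scalars. So the two normalized diagonal matrix coefficients agree. We obtain an equivariant isometry $\mathcal U:\pi\otimes\Pi\to L^2(V)$ taking $g\otimes u_0/\|u_0\|$ to $\hat\psi=\psi/\|\psi\|$.

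Define $\theta'(\varphi,g_i)\in\Pi$ by $\langle\theta'(\varphi,g_i),u\rangle=\langle\varphi,\mathcal U(g_i\otimes u)\rangle$. The reduction in Lemma 4 applies equally to $\theta'$, and $\theta'(\varphi_k,g)=u_0/(\|\psi\|\|u_0\|)$. Hence $\theta=\|\psi\|\|u_0\|\theta'$ on monomials with $j\ge k$. On all other monomials $\theta'=0$. By comparing weights, $\theta'(\varphi,g_i)$ also vanishes when $\deg\varphi\le2k$ and $i>k$. Schur orthogonality now gives
$$\int_X\mathcal M\ge\|u_0\|^2\sum_\varphi\alpha(\deg\varphi)\|\mathcal U^*\varphi\|^2=\|u_0\|^2d_\pi d_\Pi\int_{H_1\times G}\|A^{1/2}\omega(s)\hat\psi\|^2ds.$$
The formal degrees satisfy $d_\pi\asymp k$ and $d_\Pi\asymp k^3$.

Let $s$ lie within $c\eta$ of the identity. By (1) and the formula for $\omega(x)$, the operator $\omega(s)^{-1}\mathcal N\omega(s)-\mathcal N$ has degree at most two in the Fock variables and their derivatives, with coefficients $O(c\eta)$. Therefore $\|(\mathcal N-k)\omega(s)\varphi_k\|\ll c\eta k$. The part of $\omega(s)\varphi_k$ of degree above $k+\eta k/2$ thus has norm $O(c)$.

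For small fixed $c$ the integrand is consequently at least $\frac12$. Since $\dim(H_1\times G)=13$, Lemma 6 finishes the proof. ∎

## 4. Doubling

Identify $\xi\in\mathbb R^4$ with $(p,q)$, where $p=(\xi_1,\xi_3)$ and $q=(\xi_2,-\xi_4)$. There is a homomorphism $\iota:H_1\times H_1\to H_2$ with $(p,q)\iota(h_1,h_2)=(ph_1,qh_2)$ and
$$\omega(\iota(h_1,h_2))(\varphi\otimes\overline{\varphi'})=\omega(h_1)\varphi\otimes\overline{\omega(h_2)\varphi'}.$$
Define a one-parameter subgroup $a_s\in H_2$, $s>0$, by
$$(p,p)a_s=s^{-1/2}(p,p),\qquad(p,-p)a_s=s^{1/2}(p,-p).$$
Identify $A$ with its kernel $\sum\alpha(\deg\varphi)\varphi\otimes\bar\varphi$, and put $\phi_A=k^{-5/2}\omega(a_k)^{-1}A$.

**Lemma 8.** *For every Schwartz seminorm, $\mathcal S(\phi_A)\ll\eta^{-O(1)}$.*

*Proof.* On the kernel of an operator $T$ we have $\mathsf L_v(p,q)T=\mathsf L_v(p)\circ T-T\circ\mathsf L_v(q)$. By (1), applying $\mathsf L_v(p,p)$ to $\phi_A$ amounts to taking $k^{1/2}$ times a commutator of $A$. Applying $\mathsf L_v(p,-p)$ amounts to taking $k^{-1/2}$ times an anticommutator. The $L^2$-norms of words in the $\mathsf L_v(\xi)$ define the Schwartz topology.

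Say that an operator has order $d$ if it is a sum of boundedly many terms $b(\mathcal N)W$ of the following kind:

- $W$ is a word of bounded length $r$ in the Fock variables and their derivatives;
- $b$ is smooth, vanishes beyond $2k+O(1)$, and satisfies $b^{(j)}\ll k^{(d-r)/2-j}\eta^{-O_j(1)}$.

Then $A$ has order $0$. Multiplying by $\mathsf L_v(p)$ raises the order by one. Commuting with it lowers the order by one, since this either shortens $W$, or lengthens $W$ and replaces $b$ by a first difference.

All the rescaled expressions therefore have order $0$. They have rank $O(k^5)$ and operator norm $\ll\eta^{-O(1)}$, hence Hilbert–Schmidt norm $\ll k^{5/2}\eta^{-O(1)}$. ∎

Put $\mathcal K(h_1,h_2)=(k+1)^{-1/2}\sum_{i\le k}g_i(h_1)\otimes\overline{g_i(h_2)}$, so that $\|\mathcal K\|_2=1$. For $\varrho_2$-equivariant $\Psi$ of moderate growth, define
$$D(\Psi)=\int_{[H_1]^2}\big\langle\Psi(\iota(h_1,h_2)a_k),\mathcal K(h_1,h_2)\big\rangle\,dh_1dh_2.$$
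Expanding the squares in $\mathcal M$ gives
$$\mathcal M(x)=k^{5/2}(k+1)^{1/2}\,D\big(\Theta(\cdot\,;\omega(x)\phi_A)\big).\tag{4}$$

Call a Schwartz function $\phi$ on $V^r$ *null* if $(\omega(h)\phi)(0)=0$ for all $h\in H_r$. This property is preserved by $H_r$ and its Lie algebra. Our main estimate, proved in §§5–6, is the following.

**Proposition 9.** *There is $\delta_1>0$ such that $D(\Theta(\cdot\,;\phi))\ll k^{-\delta_1}\mathcal S(\phi)$ for all null $\phi$ on $V^2$.*

The function $\omega(x)\phi_A-\phi_A$ is null, because $G$ commutes with $H_2$ and fixes $0$. So (4), Lemma 8 and Proposition 9 give
$$\mathcal M(x)-\mathcal M(1)\ll k^{3-\delta_1}(\|x\|/\eta)^{O(1)}\qquad(x\in G).\tag{5}$$

## 5. The Casimir equation

Write $\mathfrak{sp}_4=\mathfrak n\oplus\mathfrak m\oplus\mathfrak n^-$, where $\operatorname{Ad}(a_s^{-1})$ acts on the summands by $s,1,s^{-1}$. The algebra $\mathfrak n$ is abelian. It consists of the maps
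$$Y^+:\ (p,p)\mapsto(pY,-pY),\quad(p,-p)\mapsto0\qquad(Y\in\mathfrak{sl}_2).$$
The $\mathfrak n$-component of $d\iota(Y,0)$ is $\frac12Y^+$. Hence
$$\operatorname{Ad}(a_k^{-1})\,d\iota(Y,0)=\tfrac k2Y^++O(1).\tag{6}$$

**Lemma 10.** *There are $c_0>0$ and $d$ such that every smooth function $\Xi$ on $\mathrm{Sp}_4(\mathbb Z)\backslash\mathrm{Sp}_4(\mathbb R)$ satisfies*
$$\int_{[H_1]^2}\Xi(\iota(h_1,h_2)a_k)\,dh_1dh_2=\int\Xi+O(k^{-c_0}\|\Xi\|_{C^d}).$$

*Proof.* This is the wavefront argument of Eskin and McMullen; see [BO] for a general version. We use quantitative mixing [KM, §2.4]: for some $c>0$ and $d$,
$$\int\Xi'(h)\,\Xi(ha_k)\,dh=\int\Xi'\int\Xi+O(k^{-c}\|\Xi'\|_{C^d}\|\Xi\|_{C^d}).$$

Let $S\cong\mathrm{SL}_2(\mathbb R)^2$ be the image of $\iota$ in $\mathrm{Sp}_4(\mathbb R)$. Its Lie algebra projects onto $\mathfrak n$, so it has a complement $\mathfrak r\subset\mathfrak m\oplus\mathfrak n^-$.

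Let $\sigma$ be small. Choose a smooth weight on $S$, supported in norm $\sigma^{-O(1)}$ and with derivatives $\ll\sigma^{-O(1)}$, whose periodization lies in $[0,1]$ and equals $1$ outside measure $O(\sigma)$. Multiply it by a bump function of integral one and radius $\sigma$ on $\mathfrak r$. Pushing forward by $(s,Y)\mapsto s\exp Y$ gives a density $\Xi'$ with $\|\Xi'\|_{C^d}\ll\sigma^{-O(1)}$ and $\int\Xi'=1+O(\sigma)$.

Since $\operatorname{Ad}(a_k^{-1})$ does not expand $\mathfrak r$, the integral in the lemma equals $\int\Xi'(h)\Xi(ha_k)\,dh+O(\sigma\|\Xi\|_{C^1})$. Take $\sigma$ to be a small negative power of $k$. ∎

**Proposition 11.** *There are $0<c_1<1$ and $d$ such that $D(\Psi)\ll k^{-c_1}\|\Psi\|_{C^d}$ for all smooth $\varrho_2$-equivariant $\Psi$.*

*Proof.* The Casimir operator $\Omega$ of $\mathfrak{sl}_2$, suitably normalized, acts on $\pi$ by $\kappa(\kappa-2)=k^2+O(k)$. By (6),
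$$k^{-2}\operatorname{Ad}(a_k^{-1})\,d\iota(\Omega\otimes1)=\Box+O(1/k),$$
where $\Box\in U(\mathfrak n)$ is fixed, real and homogeneous of degree two. Integrating by parts in $h_1$ gives
$$D((\Box-1)\Psi)\ll k^{-1}\|\Psi\|_{C^2}.\tag{7}$$

Along $\exp\mathfrak n\cong\mathbb R^3$, the operator $\Box$ is the Fourier multiplier of a real quadratic form $\mathsf q(\nu)$. For $B\ge8$ define the smooth compactly supported multipliers
$$b_0=\chi(|\nu|/B),\qquad b_1=b_0\,\chi(B|\mathsf q-1|),\qquad b_2=\frac{b_0-b_1}{\mathsf q-1}.$$
They act by convolution on the right with Schwartz functions on $\exp\mathfrak n$. Since $\operatorname{Ad}$ is polynomial on this group, $\|b_j\Psi\|_{C^d}\ll B^{O(1)}\|\Psi\|_{C^d}$. Also $\|\Psi-b_0\Psi\|_\infty\ll B^{-1}\|\Psi\|_{C^1}$, and $b_0\Psi=b_1\Psi+(\Box-1)b_2\Psi$.

Apply (7) to $b_2\Psi$. Bound $D(b_1\Psi)$ by Cauchy–Schwarz and Lemma 10 with $\Xi=|b_1\Psi|^2$. Assuming $c_0\le1$ and $d\ge2$, as we may, we get
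$$D(\Psi)\ll\|b_1\Psi\|_{L^2([H_2])}+\big(B^{-1}+B^{O(1)}k^{-c_0/2}\big)\|\Psi\|_{C^d}.\tag{8}$$

We bound the first term by a positive commutator argument, as in Mourre theory. Let $\varsigma$ be the spectral measure of $\Psi$ for $\Box$. Choose a smooth nondecreasing $\Lambda$ with $|\Lambda|\ll1/B$, such that $\Lambda'(u)=1$ for $|u-1|\le2/B$ and $\Lambda'(u)=0$ for $|u-1|\ge4/B$. Since $a_s^{-1}\Box a_s=s^2\Box$,
$$\langle\Lambda(\Box)a_s\Psi,a_s\Psi\rangle=\int\Lambda(s^2u)\,d\varsigma(u).$$
Differentiating at $s=1$ gives $\int u\Lambda'(u)\,d\varsigma\ll B^{-1}\|\Psi\|_{C^1}^2$. Hence
$$\|b_1\Psi\|_2^2\le\varsigma\{|u-1|\le2/B\}\ll B^{-1}\|\Psi\|_{C^1}^2.$$
Take $B$ to be a small power of $k$ in (8). ∎

## 6. The cusp

### 6.1. A Fourier coefficient bound

The following is a form of Kloosterman's refinement of the circle method.

**Lemma 12.** *For null $\varphi$ on $V$, $t>0$ and $n>0$,*
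$$t^{5/2}\sum_{\lambda\in L',\ Q(\lambda)=n}\varphi(t\lambda)\ll t^{1/2-2\varepsilon}(1+nt^2)^{-3}\mathcal S(\varphi).$$

*Proof.* For $t\ge\frac12$ this follows from the rapid decay of $\varphi$. For $t<\frac12$ it suffices to prove the bound $t^{1/2-\varepsilon}n^\varepsilon\mathcal S(\varphi)$ for every $\varepsilon$. Indeed, we can also apply that bound to the null function $Q^4\varphi$.

The left side is the $n$-th Fourier coefficient of $\Theta(\mathbf n(x)\mathbf m(t);\varphi)$. Because $\varphi$ is null, $\Theta$ and all its derivatives are $O(\mathcal S(\varphi))$ on a Siegel set, and hence everywhere.

Put $\upsilon_0(h)=1-\chi(4y(h))$ and $\upsilon(h)=\upsilon_0(h)/\sum_\gamma\upsilon_0(\gamma h)$, where $\gamma$ runs over $\mathbf n(\mathbb Z)\backslash\Gamma_1$. Then $\Theta(h)=\sum_\gamma\varrho_1(\gamma)^{-1}(\upsilon\Theta)(\gamma h)$. Expand in a Fourier series along $\mathbf n(\mathbb R)$:
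$$\upsilon\Theta=\sum_{r=0,1}\ \sum_{l\in\mathbb Z-r^2/4}f_l\,\mathfrak e_r.$$
Each $f_l$ is supported in $y\ge\frac14$ and is $O((1+|l|)^{-2}\mathcal S(\varphi))$.

Let $n\in\mathbb Z-s^2/4$ with $s\in\{0,1\}$, and let $w_c=\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}$. By the Bruhat decomposition, our coefficient is a constant times
$$\sum_{c\ge1}\sum_lK(l,n;c)\int_{\mathbb R}f_l(w_c\mathbf n(x)\mathbf m(t))e(-nx)\,dx,$$
where $K$ is the Kloosterman sum for $\varrho_1$. The integrand vanishes unless $c\le2/t$ and $|x|\le2t/c$.

The representation $\varrho_1$ is the Weil representation of the lattice $(\mathbb Z,-x^2)$. Shintani's formula for its entries [Sh, Proposition 1.6] gives
$$|K(l,n;c)|=\frac1{\sqrt{2c}}\Bigg|\sum_{d\in(\mathbb Z/c)^\times}\ \sum_{u\bmod c}e\Big(\frac{\bar d(u^2+ru+l')+dn'-su}c\Big)\Bigg|,$$
where $l'=l+r^2/4$ and $n'=n+s^2/4$ are integers.

The double sum factors over prime powers. At an odd prime power, completing the square leaves a Kloosterman or Salié sum, to which the Weil–Salié bound applies. At a power of two, bound the Gauss sum in $u$ and sum trivially in $d$. If $c=2^jc'$ with $c'$ odd, this gives $K\ll2^jc'^{\,1/2+\varepsilon}(4n,c')^{1/2}$. The total is therefore
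$$\ll t\,\mathcal S(\varphi)\sum_{2^jc'\le2/t}c'^{\,-1/2+\varepsilon}(4n,c')^{1/2}\ll t^{1/2-\varepsilon}n^\varepsilon\mathcal S(\varphi).\qquad∎$$

### 6.2. Truncation

Fix a null $\phi$ on $V^2$ and write $\Theta=\Theta(\cdot\,;\phi)$. Use Iwasawa coordinates
$$h=\mathbf n(B)\,\mathbf m\begin{pmatrix}t_1&ut_2\\0&t_2\end{pmatrix}o,$$
with $o$ in the maximal compact subgroup. If $\xi_0=(0,0,1,0)$, then $t_1=|\xi_0h|^{-1}$. Moreover
$$|(\omega(h)\phi)(\lambda_1,\lambda_2)|=(t_1t_2)^{5/2}\,\big|(\omega(o)\phi)(t_1\lambda_1,t_2(u\lambda_1+\lambda_2))\big|.\tag{9}$$

Let $\Theta_0$ be the subsum of $\Theta$ with $\lambda_1=0$, and let $d_t=\mathbf m(\operatorname{diag}(t,1))$. By (9),
$$\Theta_0(h)=\lim_{t\to\infty}t^{-5/2}\Theta(\mathsf u\,d_th),$$
uniformly for $\mathsf u$ in the unipotent radical of the stabilizer of the line $\mathbb R\xi_0$. If $\gamma\in\Gamma_2$ fixes this line, then $d_t\gamma=\gamma\mathsf u_td_t$ with $\mathsf u_t$ in that radical. Hence $\Theta_0(\gamma h)=\varrho_2(\gamma)\Theta_0(h)$.

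For a primitive vector $\xi=\xi_0\gamma\in\mathbb Z^4$ we may therefore define $\Theta_\xi(h)=\varrho_2(\gamma)^{-1}\Theta_0(\gamma h)$. It depends only on $\pm\xi$. For $R$ larger than an absolute constant, put
$$\Theta^\sharp(h)=\sum_{\pm\xi}\chi(R|\xi h|^2)\,\Theta_\xi(h),\qquad\Theta^\flat=\Theta-\Theta^\sharp.$$
Both functions are $\varrho_2$-equivariant.

**Lemma 13.** $\|\Theta^\flat\|_{C^d}\ll R^{5/4}\mathcal S(\phi)$.

*Proof.* We work on a Siegel set $t_1\gg t_2\gg1$ and omit the factor $\mathcal S(\phi)$. By (9) and nullity, for every $j$,
$$\Theta-\Theta_0\ll t_1^{-j},\qquad\Theta_0\ll t_1^{5/2}t_2^{-j}.$$
The second bound needs only $t_2\gg1$. Thus $\Theta-\chi(Rt_1^{-2})\Theta_0\ll R^{5/4}$.

If $(\xi_1,\xi_2)\ne0$, then $|\xi h|\gg1$, so $\xi$ does not contribute. There remain $O(t_1t_2)$ contributing vectors $\xi=(0,0,\xi_3,\xi_4)$ with $\xi_4\neq0$. For these we can take $\gamma\in\mathbf m(\mathrm{SL}_2(\mathbb Z))$. The coordinates of $\gamma h$ satisfy $t_1'\le t_2$ and $t_1't_2'=t_1t_2$, so $t_2'\ge t_1$. These terms total $O(1)$.

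Derivatives replace $\phi$ by other null functions, and the cutoffs by bounded functions supported where $R|\xi h|^2\asymp1$. The same bounds apply. ∎

### 6.3. The unbounded part

**Lemma 14.** *For $R\le k$ we have $D(\Theta^\sharp)\ll k^{2\varepsilon}(k^{-1/20}+R^{-1/2})\mathcal S(\phi)$.*

*Proof.* We again omit $\mathcal S(\phi)$.

*Unfolding.* By the previous proof, the sum of the absolute values of the terms of $\Theta^\sharp$ has moderate growth. Since $\mathcal K$ decays rapidly, we may unfold.

The orbits of $\mathrm{SL}_2(\mathbb Z)^2$ on primitive vectors $(p,q)$ have representatives $\xi=((0,m_1),(0,m_2))$, with $m_1,m_2\ge0$ coprime. Taking $\gamma=\mathbf m(a)$, where $a\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(m_2,m_1)$, gives
$$\Theta_\xi(h)=\sum_{\lambda\in L'}(\omega(h)\phi)(m_2\lambda,m_1\lambda)\,\mathfrak e_{(m_2\lambda,m_1\lambda)}.$$
If $m_1m_2=0$, this function and its cutoff are invariant under $\mathbf n(\mathbb R)$ in one of the variables $h_j$. Such orbits contribute zero, because the $g_i$ are cuspidal.

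Otherwise put $M=m_1m_2$. The stabilizer is $\mathbf n(\mathbb Z)^2$. Integration over $\mathbf n(\mathbb R/\mathbb Z)^2$ pairs the terms with $Q(\lambda)=n$ against $W_{i,nm_2^2}(h_1)\otimes\overline{W_{i,nm_1^2}(h_2)}$. Only $n>0$ survives.

The remaining variables are $p=(0,m_1)h_1$ and $q=(0,m_2)h_2$. The measure is a constant times $M^{-2}dp\,dq$, and $\sqrt{y(h_1)y(h_2)}=M/(|p||q|)$. Let $t_1,t_2,o$ be the Iwasawa coordinates of $\gamma\iota(h_1,h_2)a_k$. The function $(\omega(o)\phi)(0,\cdot)$ is null on $V$. Lemmas 3 and 12 therefore give
$$D(\Theta^\sharp)\ll k^{1/2}\sum_{m_1,m_2,n}\frac{\beta(nm_1^2)\beta(nm_2^2)}M\,I,\tag{10}$$
where
$$I=\iint_{t_1^2\ge R/2}t_1^{5/2}t_2^{1/2-2\varepsilon}(1+nt_2^2)^{-3}\frac{dp\,dq}{|p||q|}.$$

*The integral.* Put $\mathsf c=(k+k^{-1})/2$ and $\mathsf s=(k-k^{-1})/2$. From the definition of $a_k$,
$$t_1^{-2}=|(p,q)a_k|^2=\mathsf c(|p|^2+|q|^2)-2\mathsf s\,p\cdot q,$$
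$$M^2(t_1t_2)^{-2}=|(p,0)a_k\wedge(0,q)a_k|^2=|p|^2|q|^2+\mathsf s^2\det(p,q)^2.$$
Write $|p|=\sigma e^{\tau/2}$ and $|q|=\sigma e^{-\tau/2}$. Let $\vartheta\in[-\pi,\pi]$ be the angle from $p$ to $q$. The measure becomes $2\pi\sigma\,d\sigma\,d\tau\,d\vartheta$. Set
$$U_1=2k(\mathsf c\cosh\tau-\mathsf s\cos\vartheta)\gg1+k^2(\tau^2+\vartheta^2),\qquad U_2=1+\mathsf s^2\sin^2\vartheta\ll U_1.$$
Replace $\sigma$ by the variable $t=t_2$. The two identities above give
$$\sigma^2=\frac{M^2U_1}{kU_2t^2},\qquad t_1=\frac{kt\sqrt{U_2}}{MU_1}\ll\frac{kt}M.$$
With $N=k^2/R$, the cutoff forces $t\gg M/\sqrt N$. Hence
$$I\ll\frac{k^{3/2}}{M^{1/2}}\iint U_2^{1/4}U_1^{-3/2}d\tau\,d\vartheta\int_{t\gg M/\sqrt N}\frac{t^{-2\varepsilon}dt}{(1+nt^2)^3}.$$
The double integral is $\ll\iint U_1^{-5/4}\,d\tau\,d\vartheta\ll k^{-2}$. So
$$I\ll k^{-1/2}M^{-1/2}n^{-1/2+\varepsilon}(1+nM^2/N)^{-2}.$$

*The sum.* Put $n_j=nm_j^2$, so that $n_1n_2=(nM)^2$. Including the factor $k^{1/2}$, each term of (10) is
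$$\ll M^{-1-\varepsilon}\prod_{j=1,2}\beta(n_j)\,n_j^{-1/4+\varepsilon/2}(1+n_j/N)^{-1}.$$
Apply Cauchy–Schwarz in $n$, and then sum over $m_1,m_2$. This gives
$$D(\Theta^\sharp)\ll\sum_n\beta(n)^2n^{-1/2+\varepsilon}(1+n/N)^{-2}.$$
By (2), the range $n\le k^{1/10}$ contributes $O(k^{-2/15})$. By Lemma 3 and dyadic summation, the rest contributes $O(k^{-1/20+\varepsilon}+N^{1/2+\varepsilon}/k)$. ∎

**Proof of Proposition 9.** Proposition 11 and Lemmas 13 and 14 give
$$D(\Theta)\ll\big(k^{-c_1}R^{5/4}+k^{2\varepsilon}(k^{-1/20}+R^{-1/2})\big)\mathcal S(\phi).$$
Take $R=k^{c_1/2}$ and $\varepsilon$ small. ∎

## 7. Proofs of the main results

For $Z=h\cdot iI_2$ with $h\in\mathrm{Sp}_4(\mathbb R)$, define
$$\operatorname{ht}(Z)=\max_{0\ne\xi\in\mathbb Z^4}|\xi h|^{-2}.$$
Its logarithm is a Lipschitz function on $\mathcal A$.

**Lemma 15.** *Both $\mu_F$ and $\mu$ give mass $O(T^{-2})$ to $\{\operatorname{ht}>T\}$.*

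*Proof.* Let $\nu_T(Z)$ count the primitive vectors $\pm\xi$ with $|\xi h|^{-2}>T$. It majorizes the indicator function of $\{\operatorname{ht}>T\}$. For $\xi=(0,0,0,1)$ we have $|\xi h|^{-2}=\det Y/Y_{11}$.

Unfolding to the stabilizer of this vector gives $\mu(\nu_T)\ll T^{-2}$. By the Fourier–Jacobi expansion and (Q2), it also gives
$$\mu_F(\nu_T)=C_F'\sum_m\|F_m\|^2\int_T^\infty e^{-4\pi mt}t^{k-3}dt=C_F\int_0^\infty B\Big(\frac u{4\pi T}\Big)e^{-u}u^{k-3}du.$$
Here $B(x)=\sum_{m\le x}b(m)$, and $C_F,C_F'$ do not depend on $T$.

By (Q2) and Deligne's bound, $b$ is the Dirichlet convolution of $m\mapsto m$ with a sequence $b'$ satisfying $\sum|b'(m)|m^{-2}\ll1$ and $\sum b'(m)m^{-2}\asymp1$. So $B(x)\ll x^2$ uniformly, while $\lim_{x\to\infty}B(x)/x^2\asymp1$. Consequently
$$T^2\mu_F(\nu_T)\ll\lim_{T'\to0}T'^{\,2}\mu_F(\nu_{T'}).$$

By lattice point counting, $T'^{\,2}\nu_{T'}$ tends pointwise to an absolute constant. For $T'\le1$ it is $O(1+\operatorname{ht}^2)$, which is $\mu_F$-integrable because $F$ is cuspidal. By dominated convergence, the limit on the right is that constant. ∎

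**Proof of Theorem 1.** Assume that $\Phi$ is real and $\|\Phi\|_\infty+\operatorname{Lip}\Phi\le1$. For large $T$ put $\Phi'=(\Phi-c)\chi(\operatorname{ht}/T)$, with $c$ chosen so that $\mu(\Phi')=0$. Then $\|\Phi'\|_\infty+\operatorname{Lip}\Phi'\ll1$. By Lemma 15,
$$\mu_F(\Phi)-\mu(\Phi)=\mu_F(\Phi')+O(T^{-2}).$$

By reduction theory, the support of $\Phi'$ is represented by elements $x\in G$ with $\|x\|\ll T^{O(1)}$. So (5) gives
$$\int_X\Phi'\mathcal M=\int_X\Phi'\,(\mathcal M-\mathcal M(1))\ll k^{3-\delta_1}(T/\eta)^{O(1)}.$$
Combining this with (3) and Lemma 7,
$$\mu_F(\Phi)-\mu(\Phi)\ll T^{-2}+\eta^{1/2}+k^{-\delta_1}(T/\eta)^{O(1)}.$$
Take $T=\eta^{-1}$ to be a small power of $k$. The statement for bounded continuous functions follows from the portmanteau theorem. ∎

**Proof of Corollary 2.** (a) Approximate the indicator function of $B$ from above and below by functions with Lipschitz constant $k^{\delta/2}$. This gives $\mu_F(B)=\mu(B)+O(k^{-\delta/2})$. Since $\dim\mathcal A=6$, we have $\mu(B)\gg k^{-6\delta/14}$.

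(b) We use the potential-theoretic method of Shiffman–Zelditch and Rudnick [Ru]. Normalize $F$ so that $d\mu_F=e^{ku}d\mu$, where $u=k^{-1}\log(|F|^2(\det Y)^k)$. Work in a fixed compact subset of $\mathbb H_2$, with Euclidean balls. Since $\log|F|$ is subharmonic,
$$u(Z)\le\operatorname{avg}_{B(Z,s)}u+O(s^2).\tag{11}$$
Taking $s=k^{-1/2}$ and using Jensen's inequality gives $u\le O(k^{-1}\log k)$.

Put $r=k^{-\delta/8}$. Theorem 1, applied to a bump function, shows that every ball of radius $r$ contains a point $Z$ with $e^{ku(Z)}\ge\frac12$. By (11) and the upper bound for $u$, the average of $|u|$ over $B(Z,2r)$ is $O(r^2)$. Hence $u=O(k^{-\delta/4})$ in $L^1$ on compact sets. The Poincaré–Lelong formula $\frac i{2\pi}\partial\bar\partial u=\frac1k[Z_F]-\omega_0$ completes the proof. ∎

## References

- [BO] Y. Benoist, H. Oh, *Effective equidistribution of S-integral points on symmetric varieties*, Ann. Inst. Fourier 62 (2012).
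- [Bo] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).
- [CL] J. Cogdell, W. Luo, *The Bergman kernel and mass equidistribution on the Siegel modular variety*, Forum Math. 23 (2011).
- [dFS] A. de Faveri, Z. Shem-Tov, *Mass equidistribution for lifts on hyperbolic 4-manifolds*, arXiv:2603.01817.
- [EZ] M. Eichler, D. Zagier, *The Theory of Jacobi Forms*, Birkhäuser, 1985.
- [HL] J. Hoffstein, P. Lockhart, *Coefficients of Maass forms and the Siegel zero*, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).
- [HS] R. Holowinsky, K. Soundararajan, *Mass equidistribution for Hecke eigenforms*, Ann. of Math. 172 (2010).
- [JLS] J. Jääsaari, S. Lester, A. Saha, *Mass equidistribution for Saito–Kurokawa lifts*, Geom. Funct. Anal. 34 (2024).
- [KK] H. Katsurada, H. Kim, *Rankin–Selberg convolution for the Duke–Imamoğlu–Ikeda lift*, preprint, 2022.
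- [KM] D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996).
- [KS] W. Kohnen, N.-P. Skoruppa, *A certain Dirichlet series attached to Siegel modular forms of degree two*, Invent. Math. 95 (1989).
- [KZ] W. Kohnen, D. Zagier, *Values of L-series of modular forms at the center of the critical strip*, Invent. Math. 64 (1981).
- [Li] S.-C. Liu, *A note on mass equidistribution of holomorphic Siegel modular forms*, J. Number Theory 170 (2017).
- [Ne] P. Nelson, *Quantum variance on quaternion algebras, I*, arXiv:1601.02526.
- [NV] P. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).
- [Od] T. Oda, *On modular forms associated with indefinite quadratic forms of signature (2, n−2)*, Math. Ann. 231 (1977).
- [RS] S. Rallis, G. Schiffmann, *Discrete spectrum of the Weil representation*, Bull. Amer. Math. Soc. 83 (1977).
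- [Ru] Z. Rudnick, *On the asymptotic distribution of zeros of modular forms*, Int. Math. Res. Not. (2005).
- [Sh] T. Shintani, *On construction of holomorphic cusp forms of half integral weight*, Nagoya Math. J. 58 (1975).
- [SV] L. Silberman, A. Venkatesh, *On quantum unique ergodicity for locally symmetric spaces I*, arXiv, July 2004; Geom. Funct. Anal. 17 (2007).
- [Ve] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).
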